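\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Triangulations and hyperk\"ahler manifolds]
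{Triangulated projective spaces and hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14D06, 14J42, 13F55, 57Q15}

\begin{abstract}
We answer the question whether hyperk\"ahler manifolds of higher dimension
arise by smoothing the Stanley--Reisner schemes of triangulated complex
projective spaces. The first candidate is K\"uhnel's nine-vertex
triangulation of the complex projective plane, which has the Hilbert
polynomial of a fourfold of generalized Kummer type. We prove that it is not
smoothable, and that no nearby subscheme has rational singularities. The
obstruction is an automorphism of order three that survives in all embedded
deformations. In contrast, every $\CP^n$ has a triangulation that can be
smoothed to a hyperk\"ahler manifold. For the plane we give such a
triangulation with $21$ vertices.
\end{abstract}

\maketitle

\tableofcontents

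\section*{Introduction}

A cycle of coordinate lines in projective space deforms to an elliptic curve,
and the four coordinate planes in $\PP^3$ deform to a K3 surface. Both are
\emph{Stanley--Reisner schemes}, that is, unions of coordinate subspaces that
meet like the faces of a simplicial complex $\Delta$. Bayer and Eisenbud
\cite{BE} showed that such a scheme $X_\Delta$ has trivial dualizing sheaf if
$\Delta$ is a closed orientable manifold. The cohomology of its structure
sheaf is the cohomology of $\Delta$. So spheres are candidates for degenerate
Calabi--Yau manifolds, and complex projective spaces are candidates for
degenerate hyperk\"ahler manifolds. Altmann and Christophersen \cite{AC}
developed the deformation theory of these schemes.

Since explicit families of hyperk\"ahler manifolds are scarce, one would like
to know whether a triangulation of $\CP^2$ can really be smoothed. Meyer
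\cite{Meyer} took up this problem in his thesis. He made computer
calculations with small triangulations, and the existence of a smoothing
remained open. To our knowledge, no smoothable triangulation of $\CP^n$ has
been exhibited for any $n\geq 2$.

The most prominent candidate is the triangulation of $\CP^2$ with nine
vertices discovered by K\"uhnel \cite{KB}. It defines a fourfold of degree
$36$ in $\PP^8$ with Hilbert polynomial $3\binom{k^2+2}{2}$. This is exactly
the Hilbert polynomial of a fourfold of generalized Kummer type with a
polarization of Beauville--Bogomolov square two. Projective models of such
fourfolds were recently studied by Agostini, Beri, Giovenzana and R\'ios
Ortiz \cite{ABGR}, and by Giovenzana, Rojas and Song \cite{GRS}, who
constructed a locally complete family in $\PP^8$.

In the first half of this paper we show that K\"uhnel's triangulation is
nevertheless \emph{not smoothable}. More precisely, its Stanley--Reisner
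scheme has a neighborhood in the Hilbert scheme in which no member has
rational singularities (Theorem \ref{not smoothable}). The proof needs
neither a computer nor a classification of hyperk\"ahler fourfolds.

The idea is to look for symmetries that cannot be deformed away. The first
order deformations of $X_\Delta$ are graded by the characters of the diagonal
torus. We find a diagonal matrix of order three, with only two eigenvalues,
on which all characters of nontrivial deformations take the value one. This
matrix then acts on every nearby subscheme, after a change of coordinates. On
a smoothing it would be a symplectic automorphism, and its eigenvalues at a
fixed point rule this out.

In the second half we show that the problem itself has a positive answer:
\emph{For each $n\geq 2$ there is a triangulation of $\CP^n$ whose
Stanley--Reisner scheme is a limit of hyperk\"ahler manifolds of type
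$\mathrm{K3}^{[n]}$} (Theorem \ref{smoothable}). We regard $\CP^n$ as a
symmetric product of the $2$-sphere. Bagchi and Datta \cite{BD11} used this
viewpoint to obtain a ten-vertex triangulation of $\CP^2$ from the
tetrahedron. What we need in addition is that the triangulation comes from a
convex function. For $n=2$ this can be achieved with the octahedron, without
introducing new vertices, and gives a smoothable triangulation with $21$
vertices (Theorem \ref{twenty-one}). We do not decide whether one with
between $10$ and $20$ vertices exists.

\section{Stanley--Reisner schemes}

We begin by fixing notation and collecting some general facts. The ground
field is $\CC$, and neighborhoods refer to the classical topology. A
\emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold
whose holomorphic $2$-forms are the multiples of a symplectic form. It has
\emph{type $\mathrm{K3}^{[n]}$} if it is a deformation of the Hilbert scheme
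of $n$ points on a K3 surface \cite{Beauville}.

Let $\Delta$ be a simplicial complex on a finite vertex set $V$, and set
$S=\CC[x_v\mid v\in V]$. For $F\subset V$ we write $x_F=\prod_{v\in F}x_v$,
and $1_F\in\ZZ^V$ for the exponent of this monomial. The monomials $x_F$ with
$F\notin\Delta$ generate an ideal $I\subset S$. The \emph{face ring}
$A=\CC[\Delta]=S/I$ is graded by $\ZZ^V$, and the monomials whose support is
a face form a basis. We set
$$
X_\Delta=\Proj(A)\subset\PP^N,\qquad N=|V|-1.
$$
Let $H$ be the Hilbert scheme of $\PP^N$, and $h\in H$ the point given by
$X_\Delta$. We call $\Delta$ \emph{smoothable} if $h$ lies in the closure of
the set of smooth subschemes.

\begin{proposition}
\label{cohomology}
The following holds:
\begin{enumerate}
\item We have $H^0(X_\Delta,\OO(d))=A_d$ and $H^i(X_\Delta,\OO(d))=0$ for all
$d,i\geq 1$.
\item The ring $H^*(X_\Delta,\OO)$ is isomorphic to $H^*(\Delta,\CC)$, and
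diagonal matrices act trivially on it.
\item If $\Delta$ is a closed orientable combinatorial manifold, then
$X_\Delta$ is Gorenstein with trivial dualizing sheaf.
\end{enumerate}
\end{proposition}

\proof
By Hochster's Theorem (\cite{BH}, Theorem 5.3.8), the local cohomology of $A$
vanishes in every multidegree that has a positive entry. This gives (i), and
shows that $H^*(X_\Delta,\OO)$ is concentrated in multidegree zero. Consider
the \v{C}ech complex for the covering by the open sets $x_v\neq 0$. Its part
of multidegree zero is the simplicial cochain complex of $\Delta$, with the
usual cup product. This gives (ii). For (iii) see \cite{BE}, Theorem 6.1.
\qed

\medskip
By (i), the tangent space of the Hilbert scheme is $T_hH=\Hom_S(I,A)_0$,
where the index refers to the total degree. The tangent space of the
$\GL_{N+1}$-orbit is spanned by the maps induced by the derivations
$x_u\partial/\partial x_v$. We denote the quotient of these two spaces by
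$T^1_\Delta$. It inherits a $\ZZ^V$-grading.

\begin{proposition}
\label{slice}
Let $g$ be a diagonal matrix of finite order that acts trivially on
$T^1_\Delta$. Then there is a locally closed analytic subspace
$h\in\Sigma\subset H$ on which $g$ acts trivially, and with the following
property: For each neighborhood $\Sigma'\subset\Sigma$ of $h$, the set
$\GL_{N+1}\cdot\Sigma'$ is a neighborhood of $h$ in $H$.
\end{proposition}

\proof
Embed the connected component of $h\in H$ equivariantly into a Grassmannian
$G$. Choose a $g$-invariant complement $W\subset T_hG$ for the tangent space
of the orbit of $h$. Since $g$ has finite order, it is linear in suitable
analytic coordinates near $h$. So there is a $g$-invariant germ of a
submanifold $\widetilde\Sigma\subset G$ with tangent space $W$. Set
$\Sigma=\widetilde\Sigma\cap H$. The map
$\GL_{N+1}\times\widetilde\Sigma\to G$ is a submersion at $(1,h)$, and the
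preimage of $H$ is $\GL_{N+1}\times\Sigma$. This gives the assertion on
neighborhoods.

The tangent space $T_h\Sigma=W\cap T_hH$ maps isomorphically onto
$T^1_\Delta$. Hence $g$ acts trivially on $\mathfrak m/\mathfrak m^2$, where
$\mathfrak m\subset\OO_{\Sigma,h}$ is the maximal ideal. Its action on each
$\OO_{\Sigma,h}/\mathfrak m^k$ is therefore unipotent and of finite order,
hence trivial. So $g$ acts trivially on $\Sigma$, after shrinking the latter.
\qed

\section{The nine-vertex triangulation}

In this and the next section, $\Delta$ denotes K\"uhnel's triangulation. We
use the description of Bagchi and Datta \cite{BD94}. The vertex set is the
affine plane $V=\FF_3^2$. We call the three lines
$\ell_j=\FF_3\times\{j\}$ the \emph{rows}, and the other nine lines
\emph{oblique}. The $36$ maximal faces are the $27$ unions of two
intersecting oblique lines, and the nine sets
$(\ell_{j-1}\cup\ell_j)\smallsetminus\{p\}$ with $p\in\ell_j$.

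We need the following known properties (see \cite{KB}, \cite{AM},
\cite{BD94}). The complex $\Delta$ is a combinatorial manifold homeomorphic
to $\CP^2$. Any three vertices form a face. A subset of $V$ is a face if and
only if its complement is not. The numbers of faces of dimension
$0,\ldots,4$ are $9,36,84,90,36$, which gives the Hilbert polynomial
mentioned in the introduction.

It follows that the minimal nonfaces are the complements of the maximal
faces. They have four elements, and come in two kinds:
\begin{align}
&(\ell_j\cup m)\smallsetminus(\ell_j\cap m),
&&\text{with $m$ an oblique line},\label{first kind}\\
&\{p\}\cup\ell_{j+1},&&\text{with $p\in\ell_j$}.\label{second kind}
\end{align}
The link of a triangle $F$ is a cycle, whose length is called the
\emph{valency} of $F$. It equals six minus the number of minimal nonfaces
containing $F$. If the valency is three, we write $F^+$ for the vertex set of
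the link. A \emph{transversal} is a triangle with one vertex in each row.

\begin{proposition}
\label{triangles}
The triangles of $\Delta$ have the following properties:
\begin{enumerate}
\item If $F$ has valency three, then $F$ and $F^+$ are both rows or both
transversals, and $F^+\cup\{v\}$ is a nonface for each $v\in F$. The map
$F\mapsto F^+$ is injective.
\item Each minimal nonface contains at most one triangle of valency five.
\item The triangles of valency six are the oblique lines.
\end{enumerate}
\end{proposition}

\proof
We go through all triangles. A row $F=\ell_j$ lies in the three minimal
nonfaces $\{p\}\cup\ell_j$ with $p\in\ell_{j-1}$, and in no other. So it has
valency three, and $F^+=\ell_{j+1}$. The sets $F^+\cup\{v\}$ with $v\in F$
are of the form (\ref{second kind}).

Next let $F=\{(i_0,0),(i_1,1),(i_2,2)\}$ be a transversal, and set
$s=i_0+i_1+i_2$. Then $F$ is a line if and only if $s=0$. It lies in no
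nonface of the form (\ref{second kind}). The line through the two vertices of
$F$ outside $\ell_j$ meets this row in $(i_j-s,j)$. If $s=0$, it follows that
$F$ lies in no minimal nonface. If $s\neq 0$, the minimal nonfaces containing
$F$ are the sets $F\cup\{v\}$ with $v\in F+(s,0)$. Then the valency is three,
and $F^+=F-(s,0)$. The transversal $F^+$ has the same invariant $s$. So it
determines $F$, and $F^+\cup\{v\}$ is a nonface for each $v\in F$.

Finally, suppose $F$ has two vertices in $\ell_j$ and one in $\ell_{j\pm 1}$.
It lies in exactly one nonface of the form (\ref{first kind}). It lies in one
nonface of the form (\ref{second kind}) if the sign is negative, and in none
otherwise. So the valency is four for the negative sign, and five for the
positive sign. We have now proved (i) and (iii). We also see that a set
(\ref{first kind}) contains one triangle of valency five, and a set
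(\ref{second kind}) contains none.
\qed

\section{First order deformations}

We now bound the set of multidegrees that occur in $T^1_\Delta$. The method
is that of Altmann and Christophersen \cite{AC}, who described the first
order deformations for arbitrary triangulated manifolds. We give direct
proofs for what is needed here.

Let $\varphi:I\to A$ be a nonzero homomorphism of multidegree $c\in\ZZ^V$ and
total degree zero. Write $c=c^+-c^-$, where $c^+,c^-\geq 0$ have disjoint
supports $a,b\subset V$. Consider the set of faces
$$
\mathcal N=\{F\in\Delta\mid a\subset F,\ F\cap b=\emptyset,\
F\cup b\notin\Delta\}.
$$
Note that if $F\in\mathcal N$, then every face that contains $F$ and is
disjoint from $b$ belongs to $\mathcal N$ as well.

\begin{lemma}
\label{coefficients}
We have $c^-=1_b$ and $1\leq|a|\leq|b|\leq 4$. The function
$\lambda:\mathcal N\to\CC$ defined by
$\varphi(x_Fx_b)=\lambda(F)x_Fx^{c^+}$ has the following properties:
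\begin{enumerate}
\item It is not identically zero, and it determines $\varphi$.
\item If $F\subset F'$ are in $\mathcal N$, then $\lambda(F)=\lambda(F')$.
\item If $\lambda(F)\neq 0$, then $F\cup b'\in\Delta$ for all proper subsets
$b'\subset b$.
\end{enumerate}
\end{lemma}

\proof
Let $M$ be a minimal nonface. Then $\varphi(x_M)$ vanishes for degree reasons
unless $x_Mx^c$ is a monomial that is nonzero in $A$. This happens for at
least one $M$. In that case $c^-=1_b$ with $b\subset M$, and the support
$F=(M\smallsetminus b)\cup a$ is a face. In particular $b$ is nonempty, and
the inequalities follow because $c$ has total degree zero. We have
$F\in\mathcal N$, and multiplication by $x_{a\smallsetminus M}$ shows
$\varphi(x_M)=\lambda(F)x_Mx^c$. This gives (i). Multiplication by
$x_{F'\smallsetminus F}$ gives (ii). If $F\cup b'$ is a nonface, then
$x_Fx_{b'}\in I$. Its image vanishes, because its multidegree has a negative
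entry. Hence $\lambda(F)=0$, which proves (iii).
\qed

\begin{proposition}
\label{degrees}
Each multidegree occurring in $T^1_\Delta$ has the form $1_F-1_{F^+}$ for
some triangle $F$ of valency three.
\end{proposition}

\proof
We keep the preceding notation. Suppose first that $b=\{v\}$, so that
$a=\{u\}$. The simplices $F\smallsetminus\{u\}$ with $F\in\mathcal N$ are
those in the link of $u$ that do not belong to the closed star of $v$. This
link is a $3$-sphere and the star is contractible, so the complement is
connected by Alexander duality. By Lemma \ref{coefficients}, the function
$\lambda$ is constant and $\varphi$ is a multiple of
$x_u\partial/\partial x_v$. Thus $\varphi$ vanishes in $T^1_\Delta$.

From now on assume $|b|\geq 2$, and choose $F\in\mathcal N$ maximal with
$\lambda(F)\neq 0$. By Lemma \ref{coefficients}, the link of $F$ is the
boundary of the simplex on $b$. Hence $|F|+|b|=6$. The case $|b|=4$ cannot
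occur, because the link of an edge has seven vertices.

Suppose $|b|=3$. Then $F$ is a triangle of valency three, and $b=F^+$. If
$a=F$, then $c=1_F-1_{F^+}$ as desired. Otherwise there is a triangle
$F'\neq F$ that contains $a$ and is disjoint from $b$. By Proposition
\ref{triangles} (i) we have $a\in\mathcal N$, whence
$\lambda(F')=\lambda(a)=\lambda(F)\neq 0$. So the link of $F'$ contains the
cycle on $b$, and therefore equals it. This contradicts the injectivity of
$F\mapsto F^+$.

It remains to exclude the case $b=\{p,q\}$. Choose an edge $E$ with
$a\subset E\subset F$. Its link $L$ is a $2$-sphere with seven vertices. Call
an edge $e$ of $L$ \emph{marked} if $E\cup e\in\mathcal N$ and
$\lambda(E\cup e)\neq 0$. For example, $F\smallsetminus E$ is marked. If $e$
is marked, then $e\cup\{p\}$ and $e\cup\{q\}$ are triangles of $L$. Let $U$
be the set of endpoints of marked edges.

We claim that $U\cup b$ comprises all vertices of $L$. Let $\{v,v'\}$ be a
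marked edge, and $w\notin b$ a neighbor of $v$ in $L$. If
$E\cup\{v\}\in\mathcal N$, then $\{v,w\}$ is marked by Lemma
\ref{coefficients} (ii). If not, then $\{v,p,q\}$ is a triangle of $L$. The
link of $v$ in $L$ is then the cycle through $v',p,q$, and $w=v'$. In both
cases $w\in U$. Now the link of $p$ in $L$ is a cycle that meets $U$, and it
stays connected if we remove $q$. So all neighbors of $p$ lie in
$U\cup\{q\}$. The same argument applies to $q$. Thus $U\cup b$ is closed under
passing to neighbors, and the claim follows.

Consequently, the triangles $E\cup\{p\}$ and $E\cup\{q\}$ lie in no minimal
nonface, except possibly $E\cup b$. If $E\cup b$ is a nonface, both have
valency five, contrary to Proposition \ref{triangles} (ii). If it is a face,
both have valency six. Then they are distinct lines with two points in
common, which is absurd.
\qed

\begin{corollary}
\label{hidden symmetry}
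Let $g$ be the diagonal matrix that multiplies the three coordinates $x_v$,
$v\in\ell_0$ with a primitive third root of unity $\zeta$, and fixes the
other six. Then $g$ acts trivially on $T^1_\Delta$.
\end{corollary}

\proof
In multidegree $1_F-1_{F^+}$, the matrix acts by $\zeta^d$ with
$d=|F\cap\ell_0|-|F^+\cap\ell_0|$. We have $d\in\{0,\pm 3\}$ for rows, and
$d=0$ for transversals.
\qed

\section{Symplectic automorphisms}

At a smooth fixed point, the eigenvalues of a symplectic automorphism come in
inverse pairs. So a nontrivial one of order three cannot have only the
eigenvalues $1$ and $\zeta$ there. The next result is a version of this fact
that allows singularities. Its proof uses the idea of lifting Poisson
brackets to blowing ups, for which compare Polishchuk \cite{Polishchuk}.

\begin{proposition}
\label{symplectic}
Let $X\subset\PP^8$ be a normal projective fourfold with trivial canonical
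sheaf, and $\sigma$ a holomorphic $2$-form with $\sigma^2\neq 0$ on a
resolution of singularities. Suppose that the matrix $g$ from Corollary
\ref{hidden symmetry} preserves $X$ and $\sigma$. Then $X$ is contained in the
linear subspace $\Lambda$ defined by $x_v=0$, $v\in\ell_0$.
\end{proposition}

\proof
Note that $\sigma$ is regular on every smooth variety birational to $X$. In
particular, $\sigma^2$ is a nonzero section of the trivial canonical sheaf,
so $\sigma$ is symplectic on the smooth locus of $X$. By normality, it defines
a $g$-invariant Poisson bracket on $\OO_X$.

Suppose $X\not\subset\Lambda$. Since $\Lambda$ has codimension three, it
meets $X$. Choose $u\notin\ell_0$ so that the affine open subset
$\Spec(B)\subset X$ given by $x_u\neq 0$ meets $\Lambda$. The action of $g$
defines a $\ZZ/3\ZZ$-grading on $B$, which is compatible with the bracket.
The algebra $B$ is generated by the three fractions $y_1,y_2,y_3$ of the form
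$x_v/x_u$ with $v\in\ell_0$, which have degree one, together with elements of
degree zero. The ideal $J=(y_1,y_2,y_3)$ is neither zero nor the unit ideal.
All elements of degree one lie in $J$, and all elements of degree two lie in
$J^2$. Checking on generators, we obtain
\begin{equation}
\label{brackets}
\{y_i,B\}\subset J\qquad\text{and}\qquad\{y_i,y_j\}\in J^2.
\end{equation}

The blowing up of $J$ has a nonempty exceptional divisor. Hence there is a
nonzero $y\in\{y_1,y_2,y_3\}$ that is not a unit in
$B'=B[y_1/y,y_2/y,y_3/y]$. Consider the derivation $\xi=y^{-1}\{y,\cdot\}$ of
the function field. By (\ref{brackets}) we have $\xi(B)\subset B'$ and
$\xi(y_j/y)=\{y,y_j\}/y^2\in B'$. So $\xi$ preserves $B'$. According to
Seidenberg \cite{Seidenberg}, a derivation of a noetherian domain containing
$\QQ$ preserves its integral closure. Thus $\xi$ is a regular vector field on
the normalization $Z$ of $\Spec(B')$.

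The function $y$ vanishes on some prime divisor of $Z$. At a general point of
this divisor, $Z$ is smooth and both $\xi$ and $\sigma$ are regular. But their
contraction is $\pm dy/y$, which has a pole there, contradiction.
\qed

\medskip
We come to our first main result.

\begin{theorem}
\label{not smoothable}
Let $\Delta$ be the nine-vertex triangulation of $\CP^2$. Then
$X_\Delta\subset\PP^8$ has a neighborhood in the Hilbert scheme in which no
member has rational singularities. In particular, $\Delta$ is not smoothable.
\end{theorem}

\proof
By Corollary \ref{hidden symmetry}, we may apply Proposition \ref{slice} to
the matrix $g$. It suffices to treat the fibers of the universal family
$\pi:\mathcal X\to\Sigma$, and we are free to shrink $\Sigma$. The matrix $g$
acts on each fiber.

By Proposition \ref{cohomology}, the ring $H^*(X_\Delta,\OO)$ is
$\CC[\eta]/(\eta^3)$, with $\eta$ of degree two. Since the groups in odd
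degree vanish, the sheaves $R^i\pi_*\OO_{\mathcal X}$ for $i=0,2,4$ are
invertible near $h$, and commute with base change. The matrix $g$ acts on
their fibers by locally constant roots of unity, which equal one at $h$. The
fibers of $\pi$ near $h$ are Gorenstein, and a nowhere vanishing section of
$\omega_{X_\Delta}$ extends to them, because
$H^1(X_\Delta,\omega_{X_\Delta})=0$. After shrinking $\Sigma$, each fiber $X$
therefore has the following properties: It is connected, has trivial
dualizing sheaf, and is not contained in $\Lambda$, and $H^2(X,\OO_X)$ is
generated by a $g$-invariant class with nonzero square.

Suppose that $X$ has rational singularities. Then $X$ is a normal variety.
Choose a $g$-equivariant projective resolution $\widetilde X\to X$. The map
$H^*(X,\OO_X)\to H^*(\widetilde X,\OO_{\widetilde X})$ is an equivariant
isomorphism of rings. Complex conjugation in the Hodge decomposition of
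$\widetilde X$ now yields a $g$-invariant holomorphic $2$-form $\sigma$ with
$\sigma^2\neq 0$. This contradicts Proposition \ref{symplectic}.
\qed

\begin{remark}
The theorem covers every flat projective family $\mathcal X$ over a disc with
closed fiber $X_\Delta$. Indeed, an invertible sheaf on $X_\Delta$ has the
same degree on all components, and those of degree zero are classified by
$H^1(\Delta,\CC^\times)=0$. So a relatively ample sheaf restricts to $\OO(k)$
for some $k\geq 1$. Shrink the disc so that $\mathcal X$ retracts onto
$X_\Delta$. Then the image of $c_1(\OO(1))$ in the vector space
$H^2(\mathcal X,\OO_{\mathcal X})$ is annihilated by $k$, hence zero. Thus
$\OO(1)$ extends, and by Proposition \ref{cohomology} its sections embed the
nearby fibers into $\PP^8$. We make no claim about nonprojective families.
\end{remark}

\section{Symmetric products}

We now turn to the construction of smoothable triangulations. In this section
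we realize certain triangulations of $\CP^n$ as limits of symmetric products
of K3 surfaces. Fix an integer $n\geq 2$.

Let $\Gamma$ be the boundary of the octahedron, with vertices
$\pm1,\pm2,\pm3$. Its face ring is the complete intersection
$$
R=\CC[x_{\pm1},x_{\pm2},x_{\pm3}]/(x_1x_{-1},x_2x_{-2},x_3x_{-3}).
$$
We realize $\Gamma$ in $\RR^6$ with the standard basis vectors as vertices,
and set $P=|\Gamma|^n\subset\RR^{6n}$. This is a complex of lattice
polytopes, namely products of simplices, which we call its \emph{cells}. The
symmetric group $S_n$ permutes the factors. The quotient $P/S_n$ is the
$n$-th symmetric product of a $2$-sphere, and thus homeomorphic to $\CP^n$.

A lattice simplex is called \emph{unimodular} if its vertices affinely
generate all lattice points in its affine span. A subdivision of a complex of
polytopes is called \emph{projective} if there is a continuous piecewise
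affine function that is convex on each polytope, and whose domains of
linearity there are precisely the pieces of the subdivision.

\begin{definition}
\label{admissible}
Let $\nu\geq 1$ be an integer. An $S_n$-invariant triangulation $T$
subdividing the cells of $\nu P$ is called \emph{admissible} if the following
holds:
\begin{enumerate}
\item Its simplices are unimodular lattice simplices.
\item It is a projective subdivision.
\item Suppose that the vertices $v_0,\ldots,v_r$, which need not be distinct,
span a simplex, and so do $\gamma_0v_0,\ldots,\gamma_rv_r$ for certain
$\gamma_i\in S_n$. Then there is a $\gamma\in S_n$ with
$\gamma v_i=\gamma_iv_i$ for all $i$.
\end{enumerate}
\end{definition}

Condition (iii) is taken from \cite{Bredon}, Chapter III, Section 1. It
ensures that the orbits of simplices form a simplicial complex $T/S_n$ whose
underlying space is $|T|/S_n$. So $T/S_n$ is a triangulation of $\CP^n$.

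\begin{proposition}
\label{existence}
Admissible triangulations exist for suitable $\nu\geq 1$.
\end{proposition}

\proof
Let $P'$ be the second barycentric subdivision of $P$. It is a projective
subdivision, and satisfies condition (iii) by \cite{Bredon}, Chapter III,
Proposition 1.1. After a dilation, its vertices are lattice points. Each
simplex of $Q=P'/S_n$ then inherits the structure of a lattice simplex from
any of its lifts, and these structures are compatible along faces.

The theorem of Knudsen, Mumford and Waterman (\cite{KKMS}, Chapter III,
Theorem 4.1) says that a finite complex of lattice polytopes has, after a
suitable dilation, a projective subdivision into unimodular simplices. Apply
this to $Q$, and let $T$ be the preimage of the resulting triangulation.
Condition (i) is clear, and (ii) holds because a composition of projective
subdivisions is projective. The two simplices occurring in (iii) have the same
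image. Let $\rho$ be the smallest simplex of $Q$ containing this image. Each
of the two lies in a lift of $\rho$, and some $\gamma\in S_n$ carries the
first lift to the second. Since the lifts map injectively to $\rho$, this
$\gamma$ has the required property.
\qed

\medskip
Given a projective scheme $Y$ with an ample invertible sheaf $L$, we write
$Y^{(n)}=Y^n/S_n$. The sheaf $L^{\boxtimes n}$ descends to an ample invertible
sheaf $L^{(n)}$ on $Y^{(n)}$, because the stabilizers act trivially on its
fibers. Its sections are the symmetric tensors in $H^0(Y,L)^{\otimes n}$. For
$Y_0=\Proj(R)$ and $L=\OO(\nu)$, the section ring of $L^{(n)}$ is thus
$C^{S_n}$, where
$$
C=\bigoplus_{k\geq 0}(R_{k\nu})^{\otimes n}.
$$
The next proof combines the degeneration attached to a convex function, as in
\cite{Mumford}, with the description of invariants in face rings, as in
\cite{Reiner}.

\begin{proposition}
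\label{degeneration}
Let $T$ be an admissible triangulation of $\nu P$, and $\Delta=T/S_n$. Then
$\OO(\nu)^{(n)}$ is very ample on $Y_0^{(n)}$, and $X_\Delta$ is a limit of
subschemes that are projectively equivalent to the image of $Y_0^{(n)}$ under
the complete linear system.
\end{proposition}

\proof
The ring $C$ has a basis $\chi^m$, where $m$ runs through the lattice points
of the complexes $k\nu P$, $k\geq 0$. We have $\chi^m\chi^{m'}=\chi^{m+m'}$ if
$m,m'$ lie in the cone over a common cell, and the product vanishes
otherwise.

Choose a function $\psi$ showing that $T$ is projective. After averaging,
perturbing and rescaling, we may assume that it is $S_n$-invariant and
integral at the vertices. Extend it homogeneously to the cone over $P$. By
unimodularity, it is integral at all our lattice points $m$. The elements
$e_m=t^{\psi(m)}\chi^m$ form a basis for an $S_n$-invariant
$\CC[t]$-subalgebra $\mathcal C\subset C[t,t^{-1}]$. Indeed, for $m,m'$ in
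the cone over a common cell we have
$$
e_me_{m'}=t^{\psi(m)+\psi(m')-\psi(m+m')}e_{m+m'},
$$
and the exponent is nonnegative by convexity. It is zero precisely if $m,m'$
lie in the cone over a common simplex of $T$. Using unimodularity again, we
see that $\mathcal C/t\mathcal C$ is the face ring $\CC[T]$.

Next we check that $\CC[T]^{S_n}=\CC[\Delta]$. For each orbit $o$ of vertices,
set $z_o=\sum_{v\in o}x_v$. By condition (iii), distinct vertices in an orbit
are not adjacent, so $z_o^d=\sum_{v\in o}x_v^d$. A monomial in the $z_o$
vanishes if its support is not a face of $\Delta$. Otherwise it is the sum of
the corresponding monomials on all lifts of this face, and these lifts form a
single orbit. Such orbit sums are a basis for the invariants, whence the
assertion.

So $\mathcal B=\mathcal C^{S_n}$ is a graded $\CC[t]$-algebra whose graded
pieces are free of finite rank. Its fiber over $t=0$ is $\CC[\Delta]$, and
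all other fibers are isomorphic to $C^{S_n}$. For each $k$, the map
$\Sym^k(\mathcal B_1)\to\mathcal B_k$ is surjective at $t=0$. It is then
surjective at some, and hence at all, $t\neq 0$. Thus $C^{S_n}$ is generated
in degree one, and $\Proj(\mathcal B)$ is the desired flat family of
subschemes.
\qed

\begin{corollary}
\label{limit of products}
In this situation, $X_\Delta\subset\PP^N$ is a limit of subschemes $Y^{(n)}$
embedded by the complete linear system of $\OO_Y(\nu)^{(n)}$, where
$Y\subset\PP^5$ is a smooth K3 surface of degree eight.
\end{corollary}

\proof
Choose general quadrics $q_1,q_2,q_3$. The equations $x_ix_{-i}=tq_i$ define a
family of complete intersections $Y_t$ over a small disc, which are smooth K3
surfaces for $t\neq 0$. Taking invariants under $S_n$ is exact and commutes
with base change. So the $Y_t^{(n)}$ form a flat family, and the spaces of
sections of $\OO_{Y_t}(\nu)^{(n)}$ form a vector bundle. These sections define
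a closed embedding for $t=0$, and hence for all small $t$. The assertion now
follows from Proposition \ref{degeneration}.
\qed

\section{Smoothings}

It remains to smooth the symmetric products. That deformations of a
symplectic resolution smooth the underlying singular variety is well known,
see Namikawa \cite{Namikawa}. We include the argument because we have to keep
track of the embedding.

\begin{proposition}
\label{smoothing products}
Let $Y$ be a K3 surface, and suppose that $Y^{(n)}\subset\PP^N$ is embedded by
a complete linear system. Then $Y^{(n)}$ is a limit of hyperk\"ahler
submanifolds of type $\mathrm{K3}^{[n]}$.
\end{proposition}

\proof
Let $M$ be the Hilbert scheme of $n$ points on $Y$, and $f_0:M\to\PP^N$ the
Hilbert--Chow morphism followed by the embedding. Quotient singularities are
rational, so $f_{0*}\OO_M=\OO_{Y^{(n)}}$ and $R^1f_{0*}\OO_M=0$. The sheaf
$L=f_0^*\OO(1)$ is nef and big, whence $H^1(M,L)=0$ by Kawamata--Viehweg
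vanishing.

The pair $(M,L)$ has a smooth deformation space of dimension $20$, in which
the members have Picard number one outside a countable union of hypersurfaces
(see \cite{Beauville} and \cite{Huybrechts}, Section 1). Choose a disc $D$
through the origin that lies in none of these hypersurfaces, and let
$\mathcal M\to D$ be the induced family. After shrinking $D$, the sections of
$L$ extend and define a proper morphism $f:\mathcal M\to\PP^N\times D$
extending $f_0$.

Let $s$ be the coordinate on $D$, and consider the exact sequence
$$
0\longrightarrow\OO_{\mathcal M}\stackrel{s}{\longrightarrow}
\OO_{\mathcal M}\longrightarrow\OO_M\longrightarrow 0.
$$
It shows that $s$ is surjective on $R^1f_*\OO_{\mathcal M}$. By Nakayama's
Lemma, this sheaf vanishes after shrinking $D$. Consequently
$f_*\OO_{\mathcal M}$, which is flat over $D$, restricts to
$f_{s*}\OO_{M_s}$ on each fiber. The map
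$\OO_{\PP^N\times D}\to f_*\OO_{\mathcal M}$ is surjective over the origin,
and hence everywhere after shrinking once more. We thus have a flat family of
subschemes $X_s\subset\PP^N$ with $\OO_{X_s}=f_{s*}\OO_{M_s}$ and
$X_0=Y^{(n)}$.

The sheaf $f_s^*\OO(1)$ is globally generated and has positive top
self-intersection, so the K\"ahler manifold $M_s$ is projective. For all but
countably many $s$ it has Picard number one. Then $f_s^*\OO(1)$ is ample,
$f_s$ is finite, and $M_s\to X_s$ is an isomorphism.
\qed

\medskip
This gives our second main result.

\begin{theorem}
\label{smoothable}
For each $n\geq 2$ there is a smoothable triangulation of $\CP^n$. In fact, if
$T$ is any admissible triangulation and $\Delta=T/S_n$, then $X_\Delta$ is a
limit of hyperk\"ahler manifolds of type $\mathrm{K3}^{[n]}$.
\end{theorem}

\proof
The second statement follows from Corollary \ref{limit of products} and
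Proposition \ref{smoothing products}. Together with Proposition
\ref{existence}, it implies the first.
\qed

\section{Triangulations with few vertices}

The proof of Proposition \ref{existence} gives no useful bound on the number
of vertices. We finish by writing down an admissible triangulation for $n=2$
and $\nu=1$.

\begin{construction}
The lattice points of $P=|\Gamma|\times|\Gamma|$ are the pairs $(u,v)$ of
vertices of the octahedron. Let $d(u,v)\in\{0,1,2\}$ be their distance in the
edge graph. Choose rational numbers
$$
w(u,v)=w(v,u)\qquad\text{with}\qquad|w(u,v)-d(u,v)|<1/10,
$$
in such a way that distinct multisets of at most three unordered pairs have
distinct total weight. This excludes finitely many hyperplanes. On each cell
of $P$, take the largest convex function having the values $w$ at the
vertices. These functions agree on common faces. Their domains of linearity
form a projective $S_2$-invariant subdivision $T$ of $P$.
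\end{construction}

\begin{proposition}
\label{octahedron}
The subdivision $T$ is an admissible triangulation.
\end{proposition}

\proof
Let $\rho\times\tau$ be a cell, and regard its vertices as the edges of the
complete bipartite graph on $\rho$ and $\tau$. Each piece of the subdivision
is given by functions $\alpha,\beta$ with $\alpha(u)+\beta(v)\leq w(u,v)$ for
all $u\in\rho$, $v\in\tau$. Its vertices are the pairs for which equality
holds. If these pairs form a forest, the piece is a unimodular simplex.

Suppose they contain a cycle. It splits into two disjoint perfect matchings
$\mu,\mu'$ between the same subsets $\rho'\subset\rho$ and
$\tau'\subset\tau$, and both have total weight
$\sum_{\rho'}\alpha+\sum_{\tau'}\beta$. By the choice of $w$, they consist of
the same unordered pairs. So for each $(u,v)\in\mu$ we have $(v,u)\in\mu'$ and
$u\neq v$. It follows that $\rho'=\tau'$, and
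$$
\sum_{(u,v)\in\mu}w(u,v)=\sum_{u\in\rho'}(\alpha(u)+\beta(u))
\leq\sum_{u\in\rho'}w(u,u).
$$
This is impossible, since $w(u,v)>w(u,u)$ for $u\neq v$. Hence $T$ is a
triangulation satisfying conditions (i) and (ii) of Definition
\ref{admissible}.

If two vertices $(a,b)$ and $(c,e)$ are adjacent in $T$, then $\{a,c\}$ and
$\{b,e\}$ are faces of $\Gamma$. If moreover $a\neq c$ and $b\neq e$, the edge
is a diagonal of the square $\{a,c\}\times\{b,e\}$, and therefore
\begin{equation}
\label{diagonal}
w(a,b)+w(c,e)<w(a,e)+w(c,b).
\end{equation}
In particular, $(a,b)$ is never adjacent to $(b,a)$.

Now let $a\neq b$ and $c\neq e$, with $\{a,b\}\neq\{c,e\}$. We claim that
$(a,b)$ is not adjacent to both $(c,e)$ and $(e,c)$. Suppose it is. If the two
sets meet, we may assume $a=c$ by symmetry. Then $a,b,e$ are pairwise adjacent
in $\Gamma$. Inequality (\ref{diagonal}) for the vertices $(a,b)$ and $(e,a)$
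reads
$$
w(a,b)+w(e,a)<w(a,a)+w(e,b).
$$
This is false, because the corresponding sums of distances are two and one. If
the two sets are disjoint, then both $a,b$ are adjacent to both $c,e$ in
$\Gamma$. The octahedron has no four pairwise adjacent vertices, so
$d(a,b)+d(c,e)\geq 3$, whereas $d(a,e)+d(c,b)=2$. This again contradicts
(\ref{diagonal}), and the claim follows.

Consider two simplices with the same orbits of vertices. If all their vertices
are fixed by $S_2$, they coincide. Otherwise we may assume, after applying an
element of $S_2$ to one of them, that they share a vertex $(a,b)$ with
$a\neq b$. By the claim, they share all other vertices as well. Since no
simplex has two vertices in the same orbit, condition (iii) holds.
\qed

\begin{theorem}
\label{twenty-one}
There is a triangulation $\Delta$ of $\CP^2$ with $21$ vertices and $192$
maximal faces such that $X_\Delta\subset\PP^{20}$ is a limit of hyperk\"ahler
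fourfolds of type $\mathrm{K3}^{[2]}$. No combinatorial triangulation of
$\CP^2$ with fewer than ten vertices is smoothable.
\end{theorem}

\proof
Apply Theorem \ref{smoothable} to the triangulation $T$ from Proposition
\ref{octahedron}. The vertices of $T/S_2$ are the $21$ unordered pairs of not
necessarily distinct vertices of $\Gamma$. Each of the $64$ maximal cells of
$P$ consists of six unimodular simplices, and $S_2$ permutes these $384$
simplices freely.

A combinatorial triangulation of $\CP^2$ has at least nine vertices \cite{BK},
and K\"uhnel's is the only one with nine (see \cite{AM} and \cite{BD01}). So
the second statement follows from Theorem \ref{not smoothable}.
\qed

\begin{thebibliography}{99}

\bibitem{ABGR}
D.~Agostini, P.~Beri, F.~Giovenzana, \'A.~D.~R\'ios Ortiz:
Coble duality for Jacobian Kummer fourfolds.
Preprint, arXiv:2505.14490.

\bibitem{AC}
K.~Altmann, J.~A.~Christophersen:
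Deforming Stanley--Reisner schemes.
Math.\ Ann.\ 348 (2010), 513--537.

\bibitem{AM}
P.~Arnoux, A.~Marin:
The K\"uhnel triangulation of the complex projective plane from the view
point of complex crystallography II.
Mem.\ Fac.\ Sci.\ Kyushu Univ.\ Ser.\ A 45 (1991), 167--244.

\bibitem{BD94}
B.~Bagchi, B.~Datta:
On K\"uhnel's 9-vertex complex projective plane.
Geom.\ Dedicata 50 (1994), 1--13.

\bibitem{BD01}
B.~Bagchi, B.~Datta:
A short proof of the uniqueness of K\"uhnel's 9-vertex complex projective
plane.
Adv.\ Geom.\ 1 (2001), 157--163.

\bibitem{BD11}
B.~Bagchi, B.~Datta:
From the icosahedron to natural triangulations of $\CP^2$ and
$S^2\times S^2$.
Discrete Comput.\ Geom.\ 46 (2011), 542--560.

\bibitem{BE}
D.~Bayer, D.~Eisenbud:
Graph curves.
Adv.\ Math.\ 86 (1991), 1--40.

\bibitem{Beauville}
A.~Beauville:
Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle.
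J.\ Differential Geom.\ 18 (1983), 755--782.

\bibitem{Bredon}
G.~Bredon:
Introduction to compact transformation groups.
Academic Press, New York, 1972.

\bibitem{BK}
U.~Brehm, W.~K\"uhnel:
Combinatorial manifolds with few vertices.
Topology 26 (1987), 465--473.

\bibitem{BH}
W.~Bruns, J.~Herzog:
Cohen--Macaulay rings.
Cambridge University Press, Cambridge, 1993.

\bibitem{GRS}
F.~Giovenzana, A.~Rojas, J.~Song:
A locally complete family of Kummer type hyperk\"ahler fourfolds.
Preprint, arXiv:2611.16593.

\bibitem{Huybrechts}
D.~Huybrechts:
Compact hyperk\"ahler manifolds: basic results.
Invent.\ Math.\ 135 (1999), 63--113.

\bibitem{KKMS}
G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat:
Toroidal embeddings I.
Lecture Notes in Math.\ 339, Springer, Berlin, 1973.

\bibitem{KB}
W.~K\"uhnel, T.~Banchoff:
The 9-vertex complex projective plane.
Math.\ Intelligencer 5 (1983), no.~3, 11--22.

\bibitem{Meyer}
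F.~Meyer:
Join of hexagons and Calabi--Yau threefolds.
Ph.D.\ thesis, University of Oslo, 2017.

\bibitem{Mumford}
D.~Mumford:
An analytic construction of degenerating abelian varieties over complete
rings.
Compositio Math.\ 24 (1972), 239--272.

\bibitem{Namikawa}
Y.~Namikawa:
Deformation theory of singular symplectic $n$-folds.
Math.\ Ann.\ 319 (2001), 597--623.

\bibitem{Polishchuk}
A.~Polishchuk:
Algebraic geometry of Poisson brackets.
J.\ Math.\ Sci.\ 84 (1997), 1413--1444.

\bibitem{Reiner}
V.~Reiner:
Quotients of Coxeter complexes and $P$-partitions.
Mem.\ Amer.\ Math.\ Soc.\ 95 (1992), no.~460.

\bibitem{Seidenberg}
A.~Seidenberg:
Derivations and integral closure.
Pacific J.\ Math.\ 16 (1966), 167--173.

\end{thebibliography}

\end{document}
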